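\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\it Proof: }}{~\rule{1mm}{2mm}\medskip}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathbf U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A nearly quadratic improvement of the Gilbert-Varshamov bound for linear codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
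\maketitle

\begin{abstract}
Let $V(n,w)$ be the volume of a binary Hamming ball of radius $w$. The Gilbert-Varshamov bound provides codes of length $n$ and minimum distance $d$ with $2^n/V(n,d-1)$ words. Gaborit and Z\'emor gained a factor of order $n$ for linear codes of rate $1/2$, and this gain was recently extended to all rates. We show that for every $\eps>0$, all large $n$ and $d/n$ bounded away from $0$ and $1/2$ (and below $1/2$), there is a binary \emph{linear} code with at least
$$n^{2-\eps}\frac{2^n}{V(n,d-1)}$$
words. The codes are invariant under an abelian group that has both very long and very short orbits.
\end{abstract}

\section{Introduction}
By the classical arguments of Gilbert and Varshamov, there is a binary linear code of length $n$ and minimum distance at least $d$ whose size is at least
\begin{equation}\label{eq:GV}
\frac{2^n}{V(n,d-1)},\qquad V(n,w)=\sum_{i\le w}\binom ni .
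\end{equation}
For fixed $d/n$, Jiang and Vardy \cite{JV} multiplied \eqref{eq:GV} by a factor of order $n$, using non-linear codes. Gaborit and Z\'emor \cite{GZ} obtained the same factor with linear codes, namely double circulant codes of rate $1/2$ and of special lengths. For linear codes of arbitrary rate, a factor $\sqrt n$ was found by Hao, Huang, Livshyts and Tikhomirov \cite{HHLT}; see also \cite{YZa}. It was raised to $n$ by Yuan and Zhu \cite{YZb} and by Saglam \cite{Sag}, and then reached with quasi-cyclic codes in \cite{YZc}. We know of no published factor of larger order. In this paper we obtain a factor $n^{2-o(1)}$ with {\bf linear} codes, for all rates and all large lengths.

The known linear gains have two different sources. In \cite{GZ,YZc} the code has a group of automorphisms of order about $n$, so that one only has to exclude orbits of low weight words. In \cite{YZb,Sag} there is no group, but about $n$ low weight words of a random code are linearly independent and can be removed together. We would like to multiply the two gains. The obstacle is that a group of order $\ell$ leaves only about $n/\ell$-fold independence, so that what is won on one side is lost on the other. Our main task will be to restore the missing independence.

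The paper is organized as follows. Section~\ref{sec:overview} states the result, describes the group, and introduces the notion of independence that we use. Section~\ref{sec:reduce} derives the result from three propositions. After some counting lemmas in Section~\ref{sec:count}, these are proved in Sections~\ref{sec:top}, \ref{sec:step} and \ref{sec:last}. Section~\ref{sec:comments} contains some comments.

\section{Overview of the method}\label{sec:overview}
\subsection{The improved bound}
\begin{theorem}\label{th:main}
Let $0<\eps<1/4$. For all large enough $n$ and every integer $w$ with $\eps n\le w\le(1/2-\eps)n$, there exists a binary linear code of parameters $[n,k,d>w]$ with
$$2^k\ge n^{2-\eps}\frac{2^n}{V(n,w)}.$$
\end{theorem}
Apply this in length $2n$ to the largest $w$ with $V(2n,w)\le(2n)^{2-\eps}2^n$, and pass to a subcode. We get the following, to be compared with the lower bound $bn2^n$ of \cite{GZ}.
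\begin{corollary}
For all large $n$ there is a linear $[2n,n,d]$ code with $V(2n,d)\ge n^{2-\eps}2^n$.
\end{corollary}

Call a vector \emph{light} if its weight is at most $w$. A random code of dimension $k$, invariant under a group of order $\ell$, should have about $\lambda=2^{k-n}V(n,w)/\ell$ orbits of light words. The first moment method of \cite{GZ} needs $\lambda<1$. We shall take both $\ell$ and $\lambda$ close to $n$, and show by inclusion-exclusion that the probability of having no such orbit is still positive.

Throughout, $\delta=w/n$, $h(\cdot)$ is the binary entropy function, $h=h(\delta)$, and logarithms are in base $2$. We fix integers $D\ge4$ and $b_0\ge2$, which will be large in terms of $\eps$, and put
$$J=2^{b_0^2},\qquad L=8J.$$
Implied constants depend only on $\eps,D,b_0$. The letter $c$ denotes a positive constant of this kind, not always the same one. We always assume $n$ large.

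\subsection{The group and its action}
Let $p$ be a prime between $\log^2n$ and $2\log^2n$, and let $N$ be the largest power of $p$ with $N^{D+8}\le n$. Note that $N$ exceeds any fixed power of $p$. Put
$$G=(\Z/N\Z)^D,\qquad \ell=|G|=n^{D/(D+8)-o(1)},\qquad \tau=p^{-D},$$
and let $G_p$ be the subgroup of elements of order dividing $p$.

The algebra $R=\F_2[G]$ is a product of fields $K_\chi$, its \emph{components}, one for each class of characters under squaring. Dimensions are over $\F_2$ unless stated otherwise; thus $\dim K_\chi<N$. We identify a set $I$ of components with the ideal that they span, and write $Y_I=IY$ for a module $Y$. A component is \emph{top} if its characters have order $N$, and \emph{low} otherwise. The low characters are those trivial on $G_p$, and there are $\tau\ell$ of them.

The character group has between $\ell/N$ and $2\ell/N$ cyclic subgroups of order $N$. Each defines a quotient of $G$ isomorphic to $\Z/N\Z$. We divide the $n$ coordinates into orbits of $G$ as follows.
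\begin{itemize}
\item Take $\mu=N^7$ copies of each of these quotients. They are the \emph{short} orbits.
\item Take as many copies of $G$ as will then fit, say $m$. They are the \emph{long} orbits.
\item Add at most one extra short orbit for each quotient, so that $n_0<N$ coordinates remain. These are fixed by $G$.
\end{itemize}
We have $m\ge N^8/2$ and $n=m\ell(1+O(1/N))$. The \emph{long part} of a vector $y$ is its restriction $y'\in R^m$ to the long orbits.

The orbits of $G_p$ on the non-fixed coordinates will be called \emph{cells}. They have size $p^D$ or $p$, and their number is $\Lambda=\tau n+o(\tau n)$. We have $\F_2^n=T\oplus T^\perp$. The top part $T$ consists of the vectors that have even weight on each cell and vanish on the fixed coordinates. The low part $T^\perp$ consists of the vectors constant on cells. Each top component occurs $m+\mu$ or $m+\mu+1$ times in $T$.

Split the $\mu$ original copies of each quotient into $N^3$ packets of $N^4$ orbits. Let $W\subset T^\perp$ be the module of vectors that are supported on the packets and take the same value on all orbits of a packet. It has a basis with disjoint supports of size $pN^4$, and $\dim W\le N^3\ell$. Put
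$$Z=\{v\in W:\wt(v)\le N^4\ell\},\qquad E=N\ell .$$
Then $|Z|\le(n+1)^{\ell/p}\le2^\ell$. A subspace of $W$ is \emph{large} if its dimension is at least $E$. The purpose of the short orbits is the following fact.

\begin{lemma}\label{lem:large}
List the low components by increasing order of their characters. If $\Gamma$ is a non-empty initial segment of the list and $I\subset\Gamma$ has $\dim I\ge2^{-L-1}\dim\Gamma$, then $W_I$ is large. In particular the fixed space $W^G$ is large.
\end{lemma}
\begin{proof}
Let $p^i$ be the highest order occurring in $\Gamma$, so that $p^{iD}\le p^D\dim\Gamma$. Each character of $\Gamma$ lies in at least $(N/p^i)^{D-1}$ cyclic subgroups of order $N$. Its multiplicity in $W$ is therefore at least $N^2\ell/p^{iD}$, and $\dim W_I\ge2^{-L-1}\tau N^2\ell\ge E$.
\end{proof}

\subsection{Regular random sets}
We use Gowers's box norms, see \cite[Appendix B]{GT}. For a real function $f$ on a product $U_1\times\dots\times U_s$ of finite sets,
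$$\|f\|_\square^{2^s}=\E\prod_{\omega\in\{0,1\}^s}f(u_1^{\omega_1},\dots,u_s^{\omega_s})\ \ge0,$$
where the $u_l^0,u_l^1\in U_l$ are independent and uniform. Two standard consequences of the Cauchy-Schwarz inequality are
\begin{equation}\label{eq:box}
\Big|\E\prod_\omega f_\omega(u_1^{\omega_1},\dots,u_s^{\omega_s})\Big|\le\prod_\omega\|f_\omega\|_\square
\quad\text{and}\quad
|\E f\Phi_1\cdots\Phi_s|\le\|f\|_\square ,
\end{equation}
the second when $|\Phi_l|\le1$ and $\Phi_l$ does not depend on the $l$-th variable.

Let $\U=(U_1,\dots,U_s)$ be a sequence of large subspaces of $W$, and $F$ a \emph{random} function on $W$. With $u_\omega=u_1^{\omega_1}+\dots+u_s^{\omega_s}$ independent of $F$, put
$$\|F\|_\U=\Big|\E\prod_\omega F(u_\omega)\Big|^{1/2^s}.$$
For $s=0$ this is $|\E F(0)|$. By \eqref{eq:box} and H\"older's inequality,
\begin{equation}\label{eq:gcs}
\Big|\E\prod_\omega F_\omega(u_\omega)\Big|\le\prod_\omega\|F_\omega\|_\U .
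\end{equation}
Hence $\|\cdot\|_\U$ is a seminorm. Also $|F|\le F_1$ implies $\|F\|_\U\le\|F_1\|_\U$, and $\|FF_1\|_\U^2\le\|F^2\|_\U\|F_1^2\|_\U$. If $s\ge1$, conditioning $F$ on an event of probability at least $1/2$ at most doubles $\|F\|_\U$.

Let $\cX$ be a vector space containing $W$. Points of $\cX$ are \emph{separated} if no two of them differ by an element of $Z$. A random set $S\subset\cX$ is \emph{$(\pi,s)$-regular} if the following hold for every sequence $\U$ of $\sigma$ large subspaces.
\begin{itemize}
\item[(R1)] If $1\le\sigma\le s$ and $x\in\cX$, then $\|1_S(x+\cdot)-\pi\|_\U\le\pi^{1.9}$.
\item[(R2)] If $x_1,\dots,x_t$ are separated, $t\le L$, and either $\sigma=0$ or $t2^\sigma\le2^s$, then
$$\Big\|\prod_i1_S(x_i+\cdot)\Big\|_\U\le\pi^{(1-L^{-3})t}.$$
\end{itemize}
Informally, $S$ has density $\pi$ and looks independent on the $2^s$ vertices of a random box.

\section{Codes with a nearly quadratic gain}
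\subsection{Preview}
We first choose the top part $C_0$ of the code, and record which of its cosets by low vectors contain a light word. This set is extremely sparse, and we prove only that it is regular with $s=1$ (Proposition~\ref{prop:top}).

We then add the low part of the code in about $\log n$ steps. Each step divides $\log(1/\pi)$ by a large constant and multiplies $2^s$ by almost the same constant (Proposition~\ref{prop:step}). This exchange of sparseness for independence is the heart of the proof. At the end $2^s$ is nearly $n$, and inclusion-exclusion applies to the last part of the code, which is fixed by $G$ (Proposition~\ref{prop:last}).

\subsection{Reducing the problem to three propositions}\label{sec:reduce}
Put $K(b)=32L^{1+1/b}$ and $\theta_0=N^3$. We choose initial segments $\Gamma_1,\dots,\Gamma_q$ as in Lemma~\ref{lem:large}, and set
$$A_i=\Gamma_i^N,\qquad\theta_i=\theta_{i-1}+\dim A_i,$$
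where $\Gamma_i^N$ is the direct sum of $N$ copies of the ideal. First take successive steps with $\theta_i/\theta_{i-1}\in[2K(b_0),3K(b_0)]$, as long as this keeps $\theta_i\le N^{1/2}\ell$. Then take one last step, numbered $q$, with ratio in $[2K(1),3K(1)]$. This is possible because components have dimension less than $N$, while the required $\dim\Gamma_i$ lie between $N^2$ and $O(\ell/N^{1/2})=o(\tau\ell)$. Thus $\theta_q$ is of order $N^{1/2}\ell$. Put
$$s^*=b_0^2+(q-1)(b_0^2-b_0),\qquad\lambda=2^{s^*}/2000 .$$
Since $(3K(b_0))^q\ge\ell/N^3$ and $J\le K(b_0)=2^{b_0^2+O(b_0)}$, we have
\begin{equation}\label{eq:s}
(\ell/N^3)^{1-O(1/b_0)}\le2^{s^*}\le n,
\end{equation}
with an absolute implied constant. Define the integer $k$ by
\begin{equation}\label{eq:k}
\lambda/2<3\cdot2^{k-n}V(n,w)/\ell\le\lambda .
\end{equation}

Let $A_0$ be a trivial module, and $A=A_0\oplus\dots\oplus A_q$. To the top components attach integers $r_\chi$ that differ by at most $1$. Write $r(I)=\sum_{\chi\in I}r_\chi\dim K_\chi$, and let $r$ be this sum over all top components. We can choose the $r_\chi$, and $\dim A_0\in[N^3,N^3+N]$, so that
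$$k=n-\Lambda-n_0-r+\dim A=\dim T-r+\dim A .$$
Then $r=(h-\tau)n+o(\tau n)$, whence
\begin{equation}\label{eq:r}
(h-2\tau)m+\mu+1\le r_\chi\le hm .
\end{equation}

We make three independent random choices.
\begin{itemize}
\item For each top $\chi$, let $H_\chi:T_\chi\to K_\chi^{r_\chi}$ be a uniform $K_\chi$-linear map. Put $C_0=\bigoplus\ker H_\chi$.
\item Let $\iota:A\to T^\perp$ have as its long part a uniform module homomorphism $A\to R^m$. It vanishes on the short orbits, and it copies the first $n_0$ bits of $a_0$ to the fixed coordinates.
\item Let $M:A\to W$ be a uniform module homomorphism. Its restrictions $M_i$ to the $A_i$ are independent.
\end{itemize}
Our code is
$$C=C_0+\{\iota(a)+Ma:a\in A\}.$$
It is linear and $G$-invariant, and has dimension at least $k$ when $\iota$ is injective.

Put $\cX_i=A_1\oplus\dots\oplus A_i\oplus W$. For $a_0\in A_0$, let $j(a_0)$ be the weight of its first $n_0$ bits, and
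$$\pi(a_0)=3\cdot2^{-r-\Lambda}\,V(n-n_0,w-j(a_0))/\ell .$$
Summing over $a_0$ gives
\begin{equation}\label{eq:sum}
\sum_{a_0}2^{\theta_q-\theta_0}\pi(a_0)=3\cdot2^{k-n}V(n,w)/\ell\in(\lambda/2,\lambda].
\end{equation}
The $\pi(a_0)$ are within a factor $2^{O(N)}$ of each other, so $\pi(a_0)=2^{-\theta_q+O(N)}$.

\begin{proposition}\label{prop:top}
Conditionally on an event of probability $1-o(1)$ that depends only on $(H_\chi)$ and $\iota$, the map $\iota$ is injective and there are random sets $S_{a_0}\subset\cX_q$, $a_0\in A_0$, jointly independent of $M$, with the following properties. Each $S_{a_0}$ is $(\pi(a_0),1)$-regular. If $C$ has a non-zero light word, then $a_1+\dots+a_q+Ma\in S_{a_0}$ for some $a\in A$.
\end{proposition}

\begin{proposition}\label{prop:step}
Let $S\subset\cX_i$ be $(\pi,s)$-regular and independent of $M_i$. Let $1\le b\le\min(s,b_0)$ and $\pi'=|A_i|\pi$. Suppose that
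$$\pi'^{L^3}\le\pi\le\pi'^{K(b)}<1\qquad\text{and}\qquad2^s\log(1/\pi)\le E/p .$$
Then the set
$$S'=\{x\in\cX_{i-1}:x+a+M_ia\in S\text{ for some }a\in A_i\}$$
is $(\pi',s-b+b_0^2)$-regular.
\end{proposition}

\begin{proposition}\label{prop:last}
Let $S_a\subset W$, $a\in A_0$, be random sets, jointly independent of $M_0$. Suppose that $S_a$ is $(\pi_a,s^*)$-regular, where $\pi_a=2^{-N^3+O(N)}$ and $\sum\pi_a\le\lambda$. Then with positive probability $M_0a\notin S_a$ for all $a\in A_0$.
\end{proposition}

\noindent{\it Proof of Theorem~\ref{th:main}:}
Start with the sets of Proposition~\ref{prop:top}. To each of them apply Proposition~\ref{prop:step} with $i=q$ and $b=1$, and then with $i=q-1,\dots,1$ and $b=b_0$.

At step $i$ we have $\log(1/\pi)=\theta_i+O(N)$. The first hypothesis follows, because $4K(1)\le L^3$. The product $2^s\theta_i$ starts at $O(N^{1/2}\ell)$ and decreases, which gives the second hypothesis.

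By \eqref{eq:sum}, the resulting subsets of $W$ satisfy the hypotheses of Proposition~\ref{prop:last}. If $C$ had a non-zero light word, some $M_0a_0$ would lie in the final set of index $a_0$. So with positive probability $C$ has minimum distance greater than $w$. By \eqref{eq:k},
$$2^k\ge\frac{\ell\lambda}6\cdot\frac{2^n}{V(n,w)},$$
and by \eqref{eq:s} we have $\ell\lambda/6\ge n^{2-\eps}$ when $D$ and $b_0$ are large enough.~\rule{1mm}{2mm}

\subsection{Light vectors in a coset}\label{sec:count}
We need a strict form of the information set bound for transitive codes (for the usual form see \cite{BM,RS}). We use Edmonds's theorem on disjoint bases \cite{Edm}: a linear code has $t$ disjoint information sets if every subcode $\cM$ satisfies $|\supp\cM|\ge t\dim\cM$.

\begin{lemma}\label{lem:holder}
Suppose that a code of dimension $\nu$ satisfies this condition. Let $Y$ have independent coordinates with $\gamma\le\PP(Y_i=1)\le1/2$. Then $Y$ lies in any given coset of the dual code with probability at most $\big((1+(1-2\gamma)^t)/2\big)^\nu$.
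\end{lemma}
\begin{proof}
By Fourier inversion the probability is at most $\E(1-2\gamma)^{\wt(\xi)}$, where $\xi$ is a uniform codeword. Keep only the coordinates in $t$ disjoint information sets. The word $\xi$ is uniform on each of them, so H\"older's inequality gives the bound.
\end{proof}

Let $I$ be a non-zero ideal of $R$. Every translate of an information set of $I$ meets the support of a subcode $\cM$ in at least $\dim\cM$ points. Averaging over translates,
\begin{equation}\label{eq:dense}
|\supp\cM|\ge\frac{\ell}{\dim I}\dim\cM .
\end{equation}
So Lemma~\ref{lem:holder} applies to the cosets of an ideal of codimension $\nu>0$, with $t=\lfloor\ell/\nu\rfloor$.

In the next lemma $H(Y\mid Y+\cM)$ is the entropy of $Y$ given its coset. The entropy loss caused by a parity check on three coordinates was used in \cite[Lemma 3.2]{YZc}.

\begin{lemma}\label{lem:entropy}
For $\gamma,\eta>0$ there is $c>0$ with the following property. Let $\cM$ be a binary linear code. Let $Y$ be a random vector of the same length with $\gamma\le\PP(Y_i=1)\le\delta'\le1/2-\gamma$, and $\PP(Y_i\ne Y_j)\ge\gamma$ for $i\ne j$. Then there is a subcode $\cM'$ with $\dim\cM'\ge(1-\eta)|\supp\cM'|$ and
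$$H(Y\mid Y+\cM)\le h(\delta')\dim\cM-c(\dim\cM-\dim\cM').$$
\end{lemma}
\begin{proof}
We use induction on $\dim\cM$. If $\cM'=\cM$ is allowed, it is enough to look at an information set. Otherwise, write $\cM|_S$ for the restriction to a set $S$ of coordinates, and $\nu(S)=|S|-\dim\cM|_S$. Fix a large integer $t\ge1/\eta$. Let $S$ be a minimal non-empty subset of $\supp\cM$ with $\nu(S)\ge|S|/2t$; it exists because $\supp\cM$ satisfies this inequality. We claim that
\begin{equation}\label{eq:loss}
H(Y_S\mid Y_S+\cM|_S)\le(h(\delta')-c)\dim\cM|_S .
\end{equation}
The lemma follows from \eqref{eq:loss}, the chain rule, and the induction hypothesis for the subcode that vanishes on $S$.

Suppose that $\nu=\nu(S)\ge2$. Removing one point gives $\nu-1<|S|/2t$, so $\nu<|S|/t$. Together with minimality, this shows that Lemma~\ref{lem:holder} applies to the dual of $\cM|_S$. Comparing the law of $Y_S$ with the product of its marginals, we bound the left side of \eqref{eq:loss} by
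$$|S|h(\delta')-\nu+\nu\log(1+(1-2\gamma)^t).$$
For large $t$ this is at most $(|S|-\nu)h(\delta')-\nu(1-h(\delta'))/2$, and \eqref{eq:loss} follows.

Suppose that $\nu=1$. Then $2\le|S|\le2t$, and by minimality $\cM|_S$ is the even weight code. With $\Sigma=\sum_{i\in S}Y_i$ we have $H(Y_S\mid\Sigma)\le(|S|-1)h(\delta')$. In case of equality, all the $Y_i$ have mean $\delta'$, and any $|S|-1$ of them together with $\Sigma$ are independent. This gives
$$1-2\delta'=(1-2\delta')^{|S|-1}\,\E(-1)^\Sigma ,$$
so $|S|=2$ and $\Sigma=0$ almost surely, which is excluded. The admissible pairs formed by $\delta'$ and the law of $Y_S$ make up a compact set, so \eqref{eq:loss} holds with a uniform $c$.
\end{proof}

From now on we fix $\gamma\le\eps$ and $\eta\le1/(10L)$ so small that, for all $\delta$ in our range,
\begin{equation}\label{eq:const}
h(2\gamma)\le\tfrac12\min(h,1-h),\qquad\log\big(1+(1-2\eps)^{\lfloor1/2\eta\rfloor}\big)\le\tfrac14(1-h).
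\end{equation}

\begin{lemma}\label{lem:count}
Let $\cM\subset R^t$ be a submodule of dimension $\kappa$, with $t\le L$. Let $\cF$ be a set of $t\times m$ matrices over $R$ in which each column is confined to a given coset of $\cM$, and each row has relative weight at most $\delta'\le(1-\eps)/2$. Then
\begin{itemize}
\item[(i)] $\log|\cF|\le m\kappa h(\delta')$.
\end{itemize}
Suppose moreover that in each matrix the $t\ell$ translates of the rows are at pairwise relative distance at least $\gamma$.
\begin{itemize}
\item[(ii)] If $t=1$ and $\kappa\le(1-\eta)\ell$, then $\log|\cF|\le m\kappa(h(\delta')-c)$.
\item[(iii)] If $\kappa\le(t-\frac12)\ell$ and the $t$ coordinate projections of $\cM$ have dimension at least $(1-\eta)\ell$, then $\log|\cF|\le m\kappa h(\delta')-cm\ell$.
\end{itemize}
The same holds, with the same $c$, for every quotient of $G$.
\end{lemma}
\begin{proof}
Let $Y$ be a random translate of a random column of a uniform element of $\cF$. The translation and the column index determine $Y+\cM$, so $\log|\cF|\le mH(Y\mid Y+\cM)$. An information set gives (i).

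For the other parts apply Lemma~\ref{lem:entropy} with $\gamma/2$ and $\eta/2$. In (ii), inequality \eqref{eq:dense} forces $\cM'=0$. In (iii), put $j=\kappa-\dim\cM'$. Every projection of $\cM'$ has dimension at least $(1-\eta)\ell-j$, so
$$\kappa\ge(1-\eta/2)|\supp\cM'|\ge t\ell-2\eta t\ell-tj .$$
Hence $j\ge0.3\,\ell/L$.
\end{proof}

Finally we recall a bound on Krawtchouk sums. If $j=\min(\wt(\xi),n-\wt(\xi))$, then
\begin{equation}\label{eq:kraw}
\Big|\sum_{\wt(y)\le w}(-1)^{\xi\cdot y}\Big|\le(n+1)^2\,V(n,w)\,2^{-cj}.
\end{equation}
Indeed, on the circle $|z|=z_0=\delta/(1-\delta)$ the generating polynomial $(1-z)^{\wt(\xi)}(1+z)^{n-\wt(\xi)}$ has modulus at most $(1+z_0^2)^j(1+z_0)^{n-2j}$. One concludes with Cauchy's estimate and $2^{nh}\le(n+1)V(n,w)$.

\subsection{Proof of Proposition \ref{prop:top}}\label{sec:top}
A light vector $y$ is \emph{aperiodic} if $\wt(y'+gy')\ge\gamma n$ for all non-identity $g\in G$. It is \emph{isolated} if no $y+v$ with $v\in W\setminus Z$ is light. It is \emph{admissible} if it is both. Put $\pi_*=2^{nh-\Lambda-r}$, so that $\pi_*=2^{O(N)}\pi(a_0)$ for every $a_0$. Recall that $\ell=o(\theta_q)$ and $\theta_q=o(E)$.

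\begin{lemma}\label{lem:coset}
Let $x\in\F_2^n$, and let $I$ be a set of top components, of dimension $\kappa=(1-\tau)\ell-\rho$.
\begin{itemize}
\item[(i)] If $\kappa\le(1-2\eta)\ell$, then $x+T_I$ contains at most $2^{r(I)-cm\kappa}$ aperiodic light vectors.
\item[(ii)] Otherwise it contains at most $4\pi_*2^{r(I)-cm\rho}$ light vectors, of which at most $2^{r(I)-cN^4\ell}$ are not isolated.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), count the long parts by Lemma~\ref{lem:count}(ii). Each has at most $2^{(\mu+1)\kappa}$ completions, and we conclude with \eqref{eq:r}.

For (ii), let $P$ be the law of $n$ independent bits of mean $\delta$. A light vector has $P(y)\ge2^{-nh}$, so it suffices to bound $P(x+T_I)$. The parities of the cells in the short orbits are prescribed. Each contributes at most $(1+(1-2\eps)^p)/2$, and $n(1-2\eps)^p=o(1)$.

On each long orbit we have a coset of an ideal of codimension $\tau\ell+\rho$, and we apply Lemma~\ref{lem:holder}. If $\rho\le\tau\ell$ we may take $t=p$. Otherwise $\tau\ell+\rho\le2\rho$ and we use \eqref{eq:const}. In both cases
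$$P(x+T_I)\le4\cdot2^{-\Lambda-m\rho(1+h)/2}.$$
Since $r-r(I)\le hm\rho$, the first claim follows.

If $y$ and $y+v$ are both light, then $\sqrt{P(y)P(y+v)}\ge2^{-nh}$. Repeat the computation with this weight. A cell on which $v=1$ now contributes $\frac12(4\delta(1-\delta))^{p/2}$, so we gain a factor $2^{-c\wt(v)}$. Sum over the at most $2^{N^3\ell}$ vectors $v\in W\setminus Z$.
\end{proof}

Let $C_1=C_0+\iota(A)+W$, and let $C_1'$ be its set of long parts. The \emph{rank} of a $t$-tuple of long parts is the dimension of the submodule of $R^t$ generated by its $m$ columns. For $e\in\bigoplus K_\chi^{r_\chi}$, let $\xi_e\in T$ represent the linear form $y\mapsto\sum_\chi\mathrm{Tr}(e_\chi\cdot H_\chi y_\chi)$ on $T$. The $\xi_e$ make up the invariant code $C_0^\perp\cap T$.

\begin{lemma}\label{lem:good}
The following event $\cG$ has probability $1-o(1)$.
\begin{itemize}
\item[(a)] The map $(y,a)\mapsto(y+\iota(a))'$ is injective on $C_0\oplus A$, and $C_1'$ has minimum distance at least $\gamma n$.
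\item[(b)] Every $\xi_e$ with $e\ne0$ has weight at least $\gamma n$.
\item[(c)] Every non-zero light word of $C_1'$ has trivial stabilizer and rank at least $(1-\eta)\ell$.
\item[(d)] Every light word of $C_1$ with non-zero long part is admissible.
\item[(e)] Any $t\le L$ non-zero light words of $C_1'$ in distinct orbits have rank greater than $(t-\frac12)\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Each component occurs $o(m)$ times in $A$. Together with \eqref{eq:r}, this shows that a given $K_\chi$-subspace of $K_\chi^m$, of dimension $j$ over $K_\chi$, lies in $C_1'$ with probability at most $|K_\chi|^{-jm\alpha_\chi}$, where
$$\alpha_\chi=h-2\tau\ \text{ for top }\chi,\qquad\alpha_\chi=(1+h)/2\ \text{ for low }\chi .$$
Different components are independent. Injectivity fails in component $\chi$ with probability at most $|K_\chi|^{-m\alpha_\chi}$. There are at most $\ell^\kappa$ ideals of dimension $\kappa$ and at most $\ell^D$ subgroups of $G$, and $\log n=o(\tau m)$.

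The distance claim in (a) now follows from Lemma~\ref{lem:count}(i) and \eqref{eq:const}, by summing over the ideal generated by the blocks of a word. For (b), if $e$ is non-zero exactly on components of total dimension $\kappa$, then $\xi_e'$ is uniform in $I^m$ for an ideal $I$ of dimension $\kappa$. Each support therefore accounts for at most $2^{(h+h(2\gamma)-1)m\kappa}$ expected failures.

For (c), put $\delta'=w/m\ell$, so that $h(\delta')=h+o(\tau)$. View a word with stabilizer $G_0$ as a word over $G/G_0$, a group of order $\ell'$. Let its blocks generate an ideal $I$ of dimension $\kappa$. By (a) we need only count words whose distinct translates are at relative distance at least $\gamma$. If $\kappa\le(1-\eta)\ell'$, Lemma~\ref{lem:count}(ii) bounds their expected number by $2^{-cm\kappa}$.

Suppose that $\kappa>(1-\eta)\ell'$ and $G_0$ is non-trivial. By Lemma~\ref{lem:holder} and \eqref{eq:const}, the number of words is at most $2^{m\ell'h(\delta')-m(\ell'-\kappa)(1+h)/2}$. The proportion of low characters of $G/G_0$ is $|G_0\cap G_p|\tau\ge p\tau$. Hence
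$$\sum_{\chi\in I}\alpha_\chi\dim K_\chi\ge\ell'\Big(h-2\tau+p\tau\frac{1-h}2\Big)-(\ell'-\kappa)\frac{1+h}2 ,$$
and the expected number of words is at most $2^{-\tau m\ell'}$. Summing over $G_0$ and $I$ proves (c).

In (d), aperiodicity follows from (a) and (c). For isolation, sum the last bound of Lemma~\ref{lem:coset} over the $2^{O(N^3\ell)}$ choices of a low part in $\iota(A)+W$ and of a set $I$ of non-zero top components. By (c), only case (ii) of that lemma occurs.

For (e), there are $2^{O(\ell)}$ submodules of $R^t$. By (a), (c) and Lemma~\ref{lem:count}(iii), each one of dimension at most $(t-\frac12)\ell$ accounts for at most $2^{-cn}$ expected tuples.
\end{proof}

\paragraph{The sets.}
Fix $a_0$ and write $\pi=\pi(a_0)$. To $x=a_1+\dots+a_q+v\in\cX_q$ attach the low vector $\tilde x=\iota(a_0+\dots+a_q)+v$. Let $\cN_0(x)$ be the number of admissible vectors in $\tilde x+C_0$. Let $\bar\cN(x)$ be $2^{-r}$ times the number of admissible vectors in $\tilde x+T$. We have
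$$\bar\cN(x)\le\ell\pi .$$
To see this, expand the parity conditions on the $\Lambda$ cells in characters, and use \eqref{eq:kraw} on the $n-n_0$ non-fixed coordinates. The zero and all-one vectors each contribute at most $V(n-n_0,w-j(a_0))$. All other unions of cells together contribute $o(1)$ times this amount, because cells have size at least $\log^2n$.

In each orbit of $G$ on $R^m$ choose a representative, uniformly and independently. Call an admissible vector \emph{marked} if its long part is a representative. Let $\cN_1(x)$ be the number of marked vectors in $\tilde x+C_0$. Let $\cN_2(x)$ be further independent Bernoulli variables of mean $\pi-\bar\cN(x)/\ell$. Put
$$\cN=\cN_1+\cN_2,\qquad S_{a_0}=\{x:\cN(x)\ge1\}.$$

We condition on $\cG$. By (a) and (d), a non-zero light word of $C$ is admissible. One of its translates is marked and still lies in $C$. This proves the last assertion of the proposition; it is the orbit argument of \cite{GZ}. It remains to check regularity.

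\paragraph{Condition (R2).}
Let $x_1,\dots,x_t$, $t\le L$, be pairwise equal or separated. Consider tuples of distinct marked vectors $y_i\in\tilde x_i+C_0$. If two long parts were in the same orbit, they would be equal. The two vectors would then differ by $x_i-x_j\in W$, by (a), and this difference would lie in $Z$, by isolation. That is impossible, so (e) applies.

Let $I_i$ be the set of top components in which $y_i$ is outside the span of $y_1,\dots,y_{i-1}$. By (e), $\dim I_i\ge\ell/3$. Before conditioning, the tuple satisfies all the checks $H_\chi$ with probability $\prod2^{-r(I_i)}$. Given the earlier vectors, $y_i$ lies in one of $2^{O(\ell)}$ cosets of spaces $T_{I_i}$. By Lemma~\ref{lem:coset}, the expected number of tuples is at most
\begin{equation}\label{eq:mom}
(2^{O(\ell)}\pi)^t=\pi^{t-o(1)}.
\end{equation}
The corresponding factorial moments of $\cN$ obey the same bound. This gives (R2) for $\sigma=0$. The only other case is $\sigma=t=1$, which follows from (R1).

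\paragraph{Condition (R1).}
Let $U$ be large, and let $\|\cdot\|$ be the norm $\|\cdot\|_{(U)}$, functions being evaluated at $x+\cdot$. We have $|1_{S_{a_0}}-\cN|\le\cN(\cN-1)$. Two random points of $x+U$ are separated except with probability $2^{\ell-E}$. So \eqref{eq:mom} gives $\|\cN(\cN-1)\|\le\pi^{2-o(1)}$. It is now enough to show that each of the three terms of
$$\cN-\pi=(\cN_2-\pi+\bar\cN/\ell)+(\cN_1-\cN_0/\ell)+(\cN_0-\bar\cN)/\ell$$
has norm at most $2^{-cE}$.

For the first term this follows from independence. Given the codes, the sum of the second term over $x+U$ is a sum of independent centered variables, one for each orbit of long parts. A long part has at most $|Z|$ admissible completions in $C_1$, so the variance is at most $|Z|\sum_{u\in U}\cN_0(x+u)$. Lemma~\ref{lem:coset} gives $\E\cN_0\le2^{O(\ell)}$, even without conditioning. The squared norm is therefore at most $2^{O(\ell)-E}$.

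For the third term write $\cN_0-\bar\cN=\sum_BF_B$. Here $B$ runs over the at most $2^\ell$ non-empty sets of top components, and
$$F_B(x)=2^{-r}\sum_{\substack{y\in\tilde x+T\\ \text{admissible}}}\ \prod_{\chi\in B}\big(|K_\chi|^{r_\chi}1_{H_\chi y_\chi=0}-1\big).$$

Suppose that $m\dim B\le E/4$. The product is a sum of at most $2^{E/4}$ characters $(-1)^{\xi_e\cdot y}$ with $e\ne0$. For $\zeta\in T^\perp$ and a suitable $g\in G_p$, the vector $(1+g)(\xi_e+\zeta)=(1+g)\xi_e$ is non-zero. By (b), $\xi_e+\zeta$ has weight at least $\gamma n/2$. So does its complement, since the all-one vector is in $T^\perp$. By \eqref{eq:kraw}, the sum of $(-1)^{\xi_e\cdot y}$ over all light $y\in\tilde x+T$ is at most $2^{r-cn}$ in absolute value.

We must remove from this sum the light vectors that are not admissible. Under the law $P$ above, $\wt(y'+gy')$ has mean $2\delta(1-\delta)m\ell\ge3\gamma n/2$. By the bounded differences inequality, at most $2^{r-cn}$ light vectors fail to be aperiodic. By Lemma~\ref{lem:coset}, at most $2^{r-cN^4\ell}$ light vectors of $\tilde x+T$ fail to be isolated. Thus $|F_B|\le2^{-E}$ on $\cG$.

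Suppose that $m\dim B>E/4$. We drop the conditioning, at the cost of a factor $2$, and expand $\|F_B\|^2$ as a sum over pairs $y,z$. The expectation of the factor of index $\chi\in B$ vanishes unless $z_\chi\in K_\chi y_\chi$. In all cases it lies between $0$ and $|K_\chi|^{2r_\chi}\PP(H_\chi y_\chi=H_\chi z_\chi=0)$. Hence $\|F_B\|^2$ is at most the expected number of admissible pairs
$$y\in\tilde x+u+C_0,\qquad z\in\tilde x+u'+C_0,$$
with $u,u'$ uniform in $U$, for which the set $I$ of top components where $z_\chi\notin K_\chi y_\chi$ is disjoint from $B$.

The choice of $y$, of $I$ and of the coset of $T_I$ containing the top part of $z$ contributes $2^{O(\ell)}$. If $m\dim I>E/4$, the choice of $z$ contributes $2^{-cE}$, by either case of Lemma~\ref{lem:coset}. Otherwise there are at most $2^{E/2}$ possible top parts of $z$, and each is admissible for at most $|Z|$ values of $u'$. This contributes $2^{\ell-E/2}$. So $\|F_B\|\le2^{-cE}$, which completes the proof.~\rule{1mm}{2mm}

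\subsection{Proof of Proposition \ref{prop:step}}\label{sec:step}
In this section we write $A,\Gamma,M$ for $A_i,\Gamma_i,M_i$, and put
$$d=\dim\Gamma,\qquad\beta=\tfrac18L^{-1/b}.$$
The hypotheses give $\pi^{\beta/4}\le\pi'^L$. Since $Nd\le L^3\log(1/\pi')$, they also give $2^{O(d)}=\pi'^{-o(1)}$. Let
$$X(x,a)=1_S(x+a+Ma),\qquad\cN(x)=\sum_{a\in A}X(x,a).$$
Until the last step, $\|\cdot\|=\|\cdot\|_\U$ for a fixed sequence $\U$ of $\sigma\le s-b$ large subspaces. Expressions such as $X(x,a)$ and $\cN(x)$ stand for the functions $u\mapsto X(x+u,a)$ and $u\mapsto\cN(x+u)$.

The \emph{pattern} of $(a_1,\dots,a_t)\in A^t$, $t\le L$, is the list, over $\chi\in\Gamma$, of the spaces of $K_\chi$-linear relations between the $a_{i,\chi}$. There are $2^{O(d)}$ patterns. For $B\subset\{1,\dots,t\}$, let $\nu_\chi(B)$ be the $K_\chi$-dimension of the space of relations supported on $B$. Let $\nu(B)$ be its average with weights $\dim K_\chi/d$. The tuple, or its pattern, is \emph{degenerate} if $\nu(B)\ge\beta|B|$ for some non-empty $B$.

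\paragraph{Step 1: degenerate tuples are rare.}
Let $x_1,\dots,x_t\in\cX_{i-1}$, $t\le L$, be pairwise equal or separated. Let $\cD_B$ indicate that there is a tuple $(a_j)_{j\in B}$ with $\nu(B)\ge\beta|B|$, with distinct pairs $(x_j,a_j)$, and with all $X(x_j,a_j)=1$. Put $\cD=\sum_{B\ne\emptyset}\cD_B$. We claim that
\begin{equation}\label{eq:deg}
\|\cD\|\le2^L\pi'^L .
\end{equation}
There are at most $2^{O(d)}|A|^{(1-\beta)|B|}$ tuples to consider for $\cD_B$, and for each of them the points $x_j+a_j+Ma_j$ are separated. Let $\sigma'\le\sigma$ be the largest length for which (R2) applies to $|B|$ points; then $|B|2^{\sigma'}\ge2^{\sigma-1}$. By (R2) and $|A|\le1/\pi$, the norm of $\cD_B$ for $(U_1,\dots,U_{\sigma'})$ is at most $\pi^{\beta|B|/2}$. This remains true after any common translation of the $x_j$. As $\cD_B$ is an indicator, we may discard all vertices of the box outside one face of dimension $\sigma'$. This gives $\|\cD_B\|\le\pi^{\beta/4}$, and \eqref{eq:deg} follows.

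\paragraph{Step 2: isolating one point.}
Let $\xi_1,\dots,\xi_b:A\to\Gamma$ be module homomorphisms. Let $a\in A$ be such that $\xi_l(a)$ is the identity element $e_l$ of an ideal $I_l\subset\Gamma$ of dimension at least $2^{-L-1}d$. Let $F_l$ be random functions with $|F_l|\le1$, determined by $S$ and by the restriction of $M$ to $\ker\xi_l$. Then
\begin{equation}\label{eq:iso}
\|(X(x,a)-\pi)F_1\cdots F_b\|\le\pi^{1.9}.
\end{equation}
Indeed, the law of $M$ does not change if we add $\sum_l\xi_l(\cdot)v_l$, with independent uniform $v_l\in W$. Now $F_l$ does not depend on $v_l$, while $Ma$ moves by $\sum e_lv_l$. Apply the second inequality of \eqref{eq:box} in the variables $v_l$, and then Jensen's inequality. We are left with the norm of a translate of $1_S-\pi$ for the sequence $(\U,W_{I_1},\dots,W_{I_b})$. Lemma~\ref{lem:large} and (R1) give \eqref{eq:iso}.

\paragraph{Step 3: non-degenerate patterns allow isolation.}
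Fix a non-degenerate pattern. We claim that there are a partition of $\{2,\dots,t\}$ into possibly empty sets $B_1,\dots,B_b$, and ideals $I_l$ as in Step 2, such that for $\chi\in I_l$ the vector $a_{1,\chi}$ is not in the span of the $a_{j,\chi}$, $j\in B_l$. This is a version of the Cauchy-Schwarz complexity of \cite{GT}.

Let $B$ be the set of indices not yet placed. We have $\nu(B\cup\{1\})<\beta(|B|+1)$ and $\nu(\{1\})<\beta$. By Markov's inequality, on components of total dimension at least $d/4$ we have both $\nu_\chi(B\cup\{1\})\le2\beta(|B|+1)$ and $a_{1,\chi}\ne0$. In each of them, extend $a_{1,\chi}$ to a basis of the vectors indexed by $B\cup\{1\}$. At most $4\beta|B|$ indices are left out. The same basis indices occur on components of total dimension at least $2^{-L-1}d$. These components form $I_l$, and the basis indices other than $1$ form $B_l$. Since $(4\beta)^bL<1$, no index remains after $b$ rounds.

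For independent uniform homomorphisms $\xi_l$, the probability of
\begin{equation}\label{eq:xi}
\xi_l(a_1)=e_l\quad\text{and}\quad\xi_l(a_j)=0\qquad(j\in B_l,\ 1\le l\le b)
\end{equation}
is therefore at least $2^{-O(d)}$. It is the same for all tuples with the given pattern.

\paragraph{Step 4: upper bounds.}
For separated $x_j$ and positive integers $t_j$ with sum $t\le L$, we claim that
\begin{equation}\label{eq:upper}
\Big\|\prod_j1_{\cN(x_j)\ge t_j}\Big\|\le2^{O(d)}\pi'^{\,t}.
\end{equation}
Repeat each $x_j$ exactly $t_j$ times, and for each $j$ split $A$ at random into $t_j$ parts. At the cost of a factor $L^L$, it suffices to bound
$$\cH=\prod_{j=1}^t1\{X(x_j,a)=1\text{ for some }a\in Q_j\},$$
where the sets $Q_j\subset A$ attached to equal points are disjoint. Let $\cH'$ be the same product without its first factor.

If $\cH=1$ and $\cD=0$, there is a non-degenerate tuple of witnesses. By \eqref{eq:xi},
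$$\cH\le\cD+2^{O(d)}\sum_{\text{patterns}}\E_\xi\sum_{a:\ \xi_l(a)=e_l\ \forall l}X(x_1,a)F_1\cdots F_b .$$
Here the patterns are non-degenerate, and $F_l$ indicates that every $j\in B_l$ has a witness in $Q_j\cap\ker\xi_l$. Note that $F_1\cdots F_b\le\cH'$. Write $X=\pi+(X-\pi)$, and use \eqref{eq:deg}, \eqref{eq:iso} and $|A|\pi^{1.9}\le\pi'^L$. We get
$$\|\cH\|\le2^{O(d)}\big(\pi'\|\cH'\|+\pi'^L\big),$$
and \eqref{eq:upper} follows by induction on $t$.

\paragraph{Step 5: cancellation.}
Let $\cN^*=\min(\cN,L)$. For separated $x_1,\dots,x_t$ with $1\le t\le J$, we claim that
\begin{equation}\label{eq:cancel}
\Big\|\prod_j(\cN^*(x_j)-\pi')\Big\|\le2^{O(d)}\pi'^{L/2}.
\end{equation}
Let $\cC$ indicate that some $\cN(x_j)\ge L$. By \eqref{eq:upper}, $\|\cC\|\le2^{O(d)}\pi'^L$. When $\cC=0$ the product in \eqref{eq:cancel} equals
$$\sum_{a_1,\dots,a_t}\prod_j(X(x_j,a_j)-\pi)=\Sigma_0+\Sigma_1,$$
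where $\Sigma_0$ collects the degenerate tuples and $\Sigma_1$ the others.

To bound $\Sigma_0$ when $\cC=0$, expand the product, and let $B$ be the set of indices that contribute a factor $X$. There are at most $L^t$ choices of $(a_j)_{j\in B}$ with all these factors equal to $1$. If $\cD=0$, none of them is degenerate. In a degenerate completion, adding some of the other indices must then increase $\nu$ by at least $\beta$. Such completions form a proportion at most $2^{O(d)}|A|^{-\beta}\le2^{O(d)}\pi'^L$ of all completions. Hence
$$(1-\cC)|\Sigma_0|\le O(1)\cD+2^{O(d)}\pi'^L .$$

We turn to $\Sigma_1$. The tuples that satisfy given relations form a subgroup of $A^t$, whose indicator is an average of characters. By M\"obius inversion in the lattices of subspaces of the $K_\chi^t$, the indicator of a pattern is a linear combination of characters of $A^t$, with coefficients of total absolute value $2^{O(d)}$. Multiply by the indicator of \eqref{eq:xi}, average over the $\xi_l$, and divide by the probability of \eqref{eq:xi}. This expresses $\Sigma_1$ as a linear combination, again of total weight $2^{O(d)}$, of products
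$$\Psi_1\cdots\Psi_t,\qquad\Psi_j=\sum_a\psi_j(a)(X(x_j,a)-\pi),\qquad|\psi_j|\le1 .$$
In each product, $\psi_1$ is supported on $\{a:\xi_l(a)=e_l\ \forall l\}$, and $\psi_j$ is supported on $\ker\xi_l$ for $j\in B_l$.

Truncate $\Psi_2,\dots,\Psi_t$ to the interval $[-L,L]$, and call the resulting sum $\Sigma_1^*$. Applying \eqref{eq:iso} to each term of $\Psi_1$ gives $\|\Sigma_1^*\|\le2^{O(d)}\pi'^L$. Moreover $\Sigma_1^*=\Sigma_1$ when $\cC=0$, and always $|\Sigma_1^*|\le2^{O(d)}(\cN(x_1)+1)$. Therefore
$$\Big|\prod_j(\cN^*(x_j)-\pi')-\Sigma_1^*\Big|\le(1-\cC)|\Sigma_0|+2^{O(d)}\,\cC\,(\cN(x_1)+1).$$
Finally, (R2) for one and two points, with $\pi^{-L^{-3}}\le1/\pi'$, gives $\|\cN(x_1)^2\|\le2$. So $\|\cC\,\cN(x_1)\|\le(2\|\cC\|)^{1/2}$, and \eqref{eq:cancel} follows.

\paragraph{Step 6: conclusion.}
Take a sequence of $\sigma_1\le s-b+b_0^2$ large subspaces. Let $\U$ consist of the first $\sigma=\min(\sigma_1,s-b)$ of them, and condition on the random vectors in the others. The product over the whole box becomes a product, over the box of $\U$, of $2^{\sigma_1-\sigma}\le J$ translates of the function. In the case of (R2) with $t$ points, there are $t2^{\sigma_1-\sigma}\le L$ points in all.

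These points are separated except with probability at most $L^22^{\ell-E}$. This event is negligible, because all our functions are bounded by $L$ and $2^{\sigma_1}\log(1/\pi')=o(E)$.

Thus \eqref{eq:upper} with all $t_j=1$ gives (R2) for $S'$. With all $t_j=2$, it bounds the norm of $1_{\cN\ge2}$ for the whole sequence by $\pi'^{2-o(1)}$. Since $L/2=4J$, inequality \eqref{eq:cancel} bounds that of $\cN^*-\pi'$ by $\pi'^2$. As $|1_{S'}-\cN^*|\le L\,1_{\cN\ge2}$, we obtain (R1).~\rule{1mm}{2mm}

\subsection{Proof of Proposition \ref{prop:last}}\label{sec:last}
Write $s=s^*$ and $\varpi=2^{-N^3}$, so that $\pi_a=\varpi^{1+o(1)}$. The map $M_0$ is a uniform linear map into the large space $W^G$. By (R2), the event $0\notin S_0$ has probability at least $1/2$, and it is independent of $M_0$. We condition on it, which at most doubles the bounds (R1). For $a\ne0$ put
$$g_a=1_{S_a}(M_0a)/\pi_a-1,$$
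and write $g_B=\prod_{a\in B}g_a$ and $\pi_B=\prod_{a\in B}\pi_a$. We first prove, by induction on $|B|$, that
\begin{equation}\label{eq:corr}
|\E g_B|\le\varpi^{|B|/10}\qquad\text{for }B\subset A_0\setminus\{0\},\ |B|\le2^s/100 .
\end{equation}

Let $B$ be non-empty. Choose a linear form $\xi_0$ on $A_0$ such that $B_1=\{a\in B:\xi_0(a)=1\}$ has at least $|B|/2$ elements, and put $B_0=B\setminus B_1$. By a random choice, there is a linear map $\xi=(\xi_1,\dots,\xi_{s-1})$ under which at most $|B_1|/50$ elements of $B_1$ share their image with another one. Add $\sum_{l=0}^{s-1}\xi_l(\cdot)v_l$ to $M_0$, with independent uniform $v_l\in W^G$. Since $g_{B_0}$ does not depend on $v_0$,
$$|\E g_B|^2\le\E g_{B_0}^2\cdot\E\big(\E_{v_0}g_{B_1}\big)^2 .$$
We have $g_a^2\le(g_a+2)/\pi_a$. By induction the first factor is at most $3^{|B_0|}/\pi_{B_0}\le\varpi^{-1.1|B_0|}$.

The second factor is an average over a random box of dimension $s$ in $W^G$. Each fibre of $\xi$ in $B_1$ supplies the function at two vertices. A fibre $\{a\}$ gives a function of norm at most $2\pi_a^{0.9}$, by (R1). Any other fibre $B'$ gives a function bounded by $1/\pi_{B'}$. Since $0.9\cdot0.98-0.02>0.85$, inequality \eqref{eq:gcs} bounds the second factor by $\varpi^{1.7|B_1|}$. This proves \eqref{eq:corr}.

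We finish with the Bonferroni inequalities, as in \cite{YZa}. Let $t$ be an odd integer between $10\lambda$ and $20\lambda=2^s/100$. The probability that $M_0a\notin S_a$ for all $a\ne0$ is at least
$$\sum_{|B|\le t}(-1)^{|B|}\pi_B\,\E\prod_{a\in B}(1+g_a)
=\sum_{|B|\le t}(-1)^{|B|}\pi_B\,\E g_B\sum_{\substack{B'\cap B=\emptyset\\|B'|\le t-|B|}}(-1)^{|B'|}\pi_{B'} .$$
The inner sum differs from $\prod_{a\notin B,\,a\ne0}(1-\pi_a)$ by at most $\lambda^{t+1-|B|}/(t+1-|B|)!$. Also $\sum_{|B|=j}\pi_B\le\lambda^j/j!$ and $\prod(1-\pi_a)\ge e^{-2\lambda}$. By \eqref{eq:corr}, and since $\lambda\varpi^{1/10}=o(1)$, the probability is at least
$$e^{-2\lambda}\big(2-e^{2\lambda\varpi^{1/10}}\big)-\frac{(2\lambda)^{t+1}}{(t+1)!}\ \ge\ \tfrac12e^{-2\lambda}-e^{-6\lambda}\ >0 .\quad\rule{1mm}{2mm}$$

\section{Comments}\label{sec:comments}
Our codes keep the main feature of those of \cite{GZ}, an abelian automorphism group of order close to the length, but they are not double circulant. We gave the low components a smaller rate than the top ones in order to dispose of periodic words; this device appears for cyclic $3$-groups in \cite{YZc}. In contrast with \cite{GZ}, the success probability that we prove is very small, so Theorem~\ref{th:main} is only an existence result.

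We have not removed the $\eps$ from the exponent. A factor $cn^2$ would be the analogue for codes of Klartag's bound for lattice packings \cite{Kla}. There is a heuristic reason to see $n^2$ as a natural limit for random linear codes. If a random code has $\lambda$ light words on average, one expects it to have none with probability about $e^{-\lambda}$, and there are fewer than $2^{n^2}$ linear codes of length $n$. This is not an upper bound, and Theorem~\ref{th:main} does not improve the asymptotic rate $1-h(\delta)$.

\end{document}
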